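# Gorenstein $h$-vectors of codimension four are SI-sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $h$-vector of every standard graded Gorenstein algebra of codimension four, over any field, is unimodal and is in fact an SI-sequence. This classifies the Hilbert functions of these algebras. Stanley settled codimension three in 1978, and both conclusions fail in every codimension at least five. The weak Lefschetz property can fail in codimension four. Our proof measures its failure by a linear analogue of Hall's deficiency, which we control using sheaves on $\mathbb P^3$.

## 1. Introduction

Lefschetz properties are the main tool for proving that Hilbert functions are unimodal, but they often fail. For instance, Holleben [Ho] interprets Lefschetz maps of monomial algebras as incidence matrices and constructs large families of level algebras for which some of these matrices do not have maximal rank. It is natural to ask which numerical consequences of the Lefschetz properties survive such failures. We settle a classical case of this question, that of Gorenstein algebras of codimension four.

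Let $h=(h_0,\dots,h_e)$ be the $h$-vector of a standard graded Gorenstein algebra. It is symmetric, and $h_1$ is the codimension. Put $g_j=h_j-h_{j-1}$. A symmetric vector with $h_0=1$ is an *SI-sequence* if $(g_0,\dots,g_{\lfloor e/2\rfloor})$ is the Hilbert function of a standard graded algebra. By Macaulay's theorem [BH, §4.2], this means
$$g_j\ge 0\quad (j\le e/2),\qquad g_{j+1}\le g_j^{\langle j\rangle}\quad (2\le j+1\le e/2).$$
The first condition is unimodality. The weak Lefschetz property implies both conditions, but it can fail in codimension four [Ik].

### Previous results

Stanley [St1] proved that Gorenstein $h$-vectors with $h_1\le3$ are SI-sequences, and he found a non-unimodal one with $h_1=13$. Bernstein and Iarrobino [BI] found a non-unimodal one with $h_1=5$. Every codimension at least five has non-unimodal examples, and also unimodal examples that are not SI-sequences [MZ].

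In codimension four, both unimodality and the SI property have remained open; see [St2, p. 66], [MNZ1] and [MZ]. The best results we know of are the following.

* The vector $h$ is an SI-sequence if $h_2\le7$ (Iarrobino–Srinivasan [IS]).
* It is an SI-sequence if $h_4\le33$ and the characteristic is zero (Migliore–Nagel–Zanello [MNZ1]). That paper also proves unimodality when some entry of $h$ is small relative to its degree.
* Seo and Srinivasan [SS] extended unimodality to $h_4\le 34$.
* It is unimodal up to degree $i+1$ if $e>(i^2+12i+2)/6$ [MNZ2].

### New results

**Theorem A.** *Over any field, the $h$-vector of a standard graded Gorenstein algebra of codimension at most four is an SI-sequence. In particular, it is unimodal.*

Billera and Lee [BL] proved that every SI-sequence is the $h$-vector of a simplicial polytope, and the Stanley–Reisner ring of the boundary of such a polytope is Gorenstein. We therefore obtain a complete classification.

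**Corollary.** *For a vector $h$ with $h_1\le4$, the following are equivalent over any field: $h$ is a Gorenstein $h$-vector; $h$ is an SI-sequence; $h$ is the $h$-vector of a simplicial polytope.*

The method also gives a Lefschetz theorem in codimension three.

**Theorem B.** *Let $A$ be a standard graded Artinian Gorenstein algebra of codimension at most three over an infinite field. For some $d\geq 1$ there is a $d\times d$ matrix $\mathbf L$ of linear forms such that $\mathbf L:A_{m-1}^d\to A_m^d$ has maximal rank for every $m$. Moreover, $A$ has the Sperner property: every homogeneous ideal is generated by at most $\max_m\dim A_m$ elements.*

With $d=1$ this would be the weak Lefschetz property in codimension three. That statement is false in positive characteristic and open in characteristic zero (see [Ja]), and we do not prove it.

### Outline and sources of ideas

We replace the corank of multiplication by a linear form with a deficiency $c_m$ of the kind that appears in Hall's marriage theorem (§2). The growth of $c_m$ is bounded by a sheaf-theoretic invariant $p_m$ (§3). If $p_{n+2}(R/J)>0$, then $J_n$ is either small or nearly contained in a principal ideal (§4). For the quotients of a Gorenstein algebra that violate Hall's condition, duality excludes the first alternative and induction excludes the second (§5). This gives unimodality, and a quantitative form of the argument gives Macaulay's inequalities (§6).

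Several ideas are borrowed. Lemma 2.3 is a linear version of Petridis's proof of Plünnecke's inequality [Pe]. The descent step in Lemma 4.4 is in the style of Maruyama's restriction theorem [Ma]. Induction by passing from $I$ to $I:Q$ is used in [Za] and [MNZ1] when $Q$ is a common factor. Forms with noncommuting coefficients also appear in the recent preprint [OA], none of whose results we use. Apart from standard commutative algebra and sheaf theory, the only external input to the proofs is Theorem 2.1.

### Conventions

After extending the field and factoring out a linear system of parameters, we may assume in Theorem A that the field $\mathbb K$ is algebraically closed and that the algebra is an Artinian quotient of
$$R=\mathbb K[x_0,x_1,x_2,x_3].$$
Put $V=R_1$. Modules are finitely generated and graded, and homomorphisms have degree zero. We write $h_M(m)=\dim M_m$ and $\Delta h_M(m)=h_M(m)-h_M(m-1)$. We set $a_+=\max(a,0)$, and $\binom ab=0$ for $a<b$. If $Q$ is a nonzero form of degree $u\ge1$, then
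$$P_u(m):=\Delta h_{R/(Q)}(m)=\binom{m+2}2-\binom{m+2-u}2 .$$
Note that $P_u(m)-P_u(m-1)=u$ for $m\ge u-1$.

## 2. Hall deficiency

For a module $M$ define
$$c_m(M)=\max_{N\subseteq M}\Delta h_{M/N}(m),\qquad \kappa_m(M)=\max_{N\subseteq M}\bigl(-\Delta h_N(m)\bigr),$$
where $N$ runs over all submodules. Both numbers are nonnegative, and
$$\Delta h_M(m)=c_m(M)-\kappa_m(M),\qquad \kappa_m(M)=\max_{Y\subseteq M_{m-1}}(\dim Y-\dim VY),$$
where $Y$ runs over all subspaces. Passing to a submodule does not increase $\kappa_m$. For an exact sequence $M'\to M\to M''\to0$ we have
$$c_m(M'')\le c_m(M)\le c_m(M')+c_m(M''),\tag{2.1}$$
because every quotient of $M$ is an extension of a quotient of $M''$ by a quotient of $M'$. Since $R/(Q)$ has a linear nonzerodivisor, $c_m(R/(Q))=P_u(m)$.

We use the min–max theorem for noncommutative rank.

**Theorem 2.1** (see [FR], [IQS]). *Let $\mathcal B$ be a vector space of linear maps $W\to W'$ between finite-dimensional spaces over an infinite field. Put $\kappa=\max_{Y\subseteq W}(\dim Y-\dim\mathcal BY)$. For some $d\ge1$, some element of $\mathcal B\otimes\operatorname{Mat}_d$ has a kernel of dimension exactly $d\kappa$ on $W^d$.*

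The theorem is usually stated for square matrices. The general case follows by adding zero rows or columns.

A $d\times d$ matrix $\mathbf L=\sum x_aT_a$ of linear forms defines a map $M_{m-1}^d\to M_m^d$, whose kernel has dimension at least $d\kappa_m(M)$. We say that $\mathbf L$ *computes* $c_m(M)$ if equality holds, or equivalently if the cokernel has dimension $d\,c_m(M)$. This is an open condition on $\mathbf L$, and it is preserved by block diagonal sums. So, by Theorem 2.1, a general $\mathbf L$ of suitable size computes any given finite list of numbers $c_m(M)$.

**Lemma 2.2.** *If $M$ is generated in degrees at most $a$, then $c_m(M)/\binom{m-a+2}2$ is nonincreasing for $m\ge a$. Consequently, for $k\ge a$,*
$$\sum_{m=a}^k c_m(M)\ge\frac{k-a+3}3\,c_k(M).$$

*Proof.* Choose $\mathbf L$ computing $c_m(M)$ and $c_{m+1}(M)$, with $T_0$ invertible. Then $(M^d/\mathbf LM^d)_{\ge a}$ is generated in degree $a$ over $\mathbb K[x_1,x_2,x_3]$. After passing to an initial module, it suffices to show that
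$$(r+1)|O_{r+1}|\le(r+3)|O_r|$$
for an order ideal $O$ of monomials in three variables. Writing $\deg_i$ for the exponent of $x_i$, we have
$$(r+1)|O_{r+1}|=\sum_{\mu\in O_{r+1}}\sum_i\deg_i\mu\le\sum_{\nu\in O_r}\sum_i(\deg_i\nu+1)=(r+3)|O_r|.$$
The last assertion follows by summation. ∎

**Lemma 2.3.** *Suppose that some nonzero subspace $Y\subseteq M_n$ satisfies $\dim VY\le\dim Y$. Then $M$ has a nonzero submodule whose Hilbert function is nonincreasing from degree $n$ on.*

*Proof.* Choose a nonzero $Y\subseteq M_n$ minimizing $\rho=\dim VY/\dim Y$, so that $\rho\le1$. Let $f_1,\dots,f_b$ be a basis of $R_r$, and put
$$Z_a=\Bigl\{y\in Y: f_ay\in\sum_{a'<a}f_{a'}Y\Bigr\}.$$
Then $\dim R_rY=\sum_a(\dim Y-\dim Z_a)$. We have $f_aVZ_a\subseteq\sum_{a'<a}f_{a'}VY$ and $\dim VZ_a\ge\rho\dim Z_a$. Hence
$$\dim R_{r+1}Y\le\sum_a(\dim VY-\dim VZ_a)\le\rho\dim R_rY.$$
The submodule $RY$ is as required. ∎

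For $n<k$, call $M$ **$(n,k)$-expanding** if $h_N(k)>h_N(n)$ for every nonzero submodule $N\subseteq M$.

**Lemma 2.4.**

(a) *Among the quotients $M'$ of $M$ that maximize $h_{M'}(k)-h_{M'}(n)$, there is an $(n,k)$-expanding one.*

(b) *If $M$ is $(n,k)$-expanding, then $\kappa_m(M)=0$ for all $m\le n+1$, and $M$ is $(n',k)$-expanding for all $n'\le n$.*

*Proof.* For (a), take a maximizing quotient whose kernel is maximal. The first assertion of (b) follows from Lemma 2.3. It gives $h_N(n')\le h_N(n)$ for every submodule $N$, which proves the second. ∎

In particular, for each $k$, every module $M$ has a quotient $B$ such that
$$c_k(B)=c_k(M),\qquad \kappa_m(B)=0\ \text{ for } m\le k,\qquad B\text{ is $(n,k)$-expanding for all }n<k.\tag{2.2}$$

## 3. A bound for the growth of $c_m$

For a coherent sheaf $\mathcal G$ on a projective space, define its *width* by
$$\operatorname{wd}\mathcal G=\operatorname{rank}\mathcal G+\deg\mathcal G=\deg\mathcal G(1).$$
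Here $\deg$ is the first Chern class. Thus torsion sheaves have nonnegative width, and sheaves supported in codimension at least two have width zero. Width is additive in exact sequences. On $\mathbb P^3$ it equals $\chi(\mathcal G)-2\chi(\mathcal G(-1))+\chi(\mathcal G(-2))$.

Call $\mathcal G$ *generically generated* if its global sections span its generic stalk. Such a sheaf has nonnegative degree, and its quotients are again generically generated. Therefore
$$\mathcal G'\subseteq\mathcal G,\quad\mathcal G\text{ generically generated}\quad\Longrightarrow\quad\operatorname{wd}\mathcal G'\le\operatorname{wd}\mathcal G.\tag{3.1}$$

On $\mathbb P^3=\operatorname{Proj}R$, let $\mathcal H=\ker(V\otimes\mathcal O\to\mathcal O(1))$. Then $\operatorname{wd}\mathcal H=2$ and $\operatorname{wd}\Lambda^2\mathcal H=1$. The Koszul differential gives a complex
$$M_{i-2}\otimes\Lambda^2\mathcal H\xrightarrow{\ \partial_2\ }M_{i-1}\otimes\mathcal H\xrightarrow{\ \partial_1\ }M_i\otimes\mathcal O.\tag{3.2}$$
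Put $\mathcal Z_i(M)=\ker\partial_1$ and $\mathcal E_i(M)=\operatorname{coker}\partial_1$, and define
$$p_i(M)=h_M(i)-2h_M(i-1)+\max\{\operatorname{wd}\mathcal K:\mathcal K\subseteq\mathcal Z_i(M)\}.$$
The maximum is over coherent subsheaves. It exists by (3.1), since $\mathcal Z_i(M)$ embeds in a trivial bundle. The number $p_i(M)$ depends only on the map $V\otimes M_{i-1}\to M_i$.

**Proposition 3.1.**

(a) *If $M'\to M\to M''\to0$ is exact, then $0\le p_i(M'')\le p_i(M)\le p_i(M')+p_i(M'')$.*

(b) *For every module $M$, we have $c_i(M)-c_{i-1}(M)\le p_i(M)\le c_i(M)$.*

*Proof.* (a) It suffices to treat short exact sequences. The last inequality follows from the exact sequence $0\to\mathcal Z_i(M')\to\mathcal Z_i(M)\to\mathcal Z_i(M'')$.

For the middle inequality, let $\mathcal K''\subseteq\mathcal Z_i(M'')$. Its preimage in $M_{i-1}\otimes\mathcal H$ has width $\operatorname{wd}\mathcal K''+2h_{M'}(i-1)$, and $\partial_1$ maps it into $M'_i\otimes\mathcal O$. By (3.1), the kernel $\mathcal K\subseteq\mathcal Z_i(M)$ of this map satisfies
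$$\operatorname{wd}\mathcal K\ge\operatorname{wd}\mathcal K''+2h_{M'}(i-1)-h_{M'}(i).$$
This gives $p_i(M'')\le p_i(M)$. Applying it to the zero quotient gives nonnegativity.

(b) We first construct a test sheaf. Fix finitely many coherent sheaves and finitely many numbers $c_m(M)$. Choose a general matrix $\mathbf L$, of size $d$, computing these numbers, and then a general $\ell\in V$. The Koszul complex of the commuting operators $\mathbf L$ and $\ell$,
$$0\to R(-2)^d\to R(-1)^{2d}\to R^d,$$
is the minimal resolution of a Cohen–Macaulay module $U$ of dimension two. Its sheaf $\mathcal U$ has one-dimensional support, and $H^0(\mathcal U(m))=U_m$ for all $m$.

Let $\mathcal G$ be one of the fixed sheaves. By generality, $\det\mathbf L$ vanishes at no associated point of $\mathcal G$. So $\mathbf L:\mathcal G(-1)^d\to\mathcal G^d$ is injective, and the general form $\ell$ is a nonzerodivisor on its cokernel. It follows that
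$$\mathcal Tor_1(\mathcal G,\mathcal U)=0,\qquad h^0(\mathcal G\otimes\mathcal U)\ge\chi(\mathcal G\otimes\mathcal U)=d\operatorname{wd}\mathcal G.\tag{3.3}$$

Next, we have
$$H^0(\mathcal H\otimes\mathcal U)=\ker(V\otimes U_0\to U_1)=\mathbf L\mathbb K^d\oplus\ell\,\mathbb K^d,$$
$$H^0(\Lambda^2\mathcal H\otimes\mathcal U)=\ker(\Lambda^2V\otimes U_0\to V\otimes U_1)=\operatorname{Tor}_2^R(\mathbb K,U)_2.$$
The second space has dimension $d$, so it consists of the elements $\ell\wedge\mathbf L\xi$ with $\xi\in\mathbb K^d$. Thus tensoring (3.2) with $\mathcal U$ and taking global sections gives the Koszul complex
$$M_{i-2}^d\xrightarrow{\ y\mapsto(\ell y,-\mathbf Ly)\ }M_{i-1}^{2d}\xrightarrow{\ (y,z)\mapsto\mathbf Ly+\ell z\ }M_i^d.\tag{3.4}$$

*Upper bound.* Let $\mathcal K\subseteq\mathcal Z_i(M)$. Make the construction for the sheaves $\mathcal K$ and $(M_{i-1}\otimes\mathcal H)/\mathcal K$ and the number $c_i(M)$. By (3.3), $H^0(\mathcal K\otimes\mathcal U)$ embeds in the kernel of the second map of (3.4). The cokernel of that map has dimension at most $d\,c_i(M)$. Hence
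$$\operatorname{wd}\mathcal K\le2h_M(i-1)-h_M(i)+c_i(M),$$
which gives $p_i(M)\le c_i(M)$.

*Lower bound.* Replace $M$ by a quotient as in (2.2), with $k=i$. This preserves $c_i$ and does not increase $c_{i-1}$ or $p_i$. So we may assume that $\kappa_{i-1}(M)=\kappa_i(M)=0$.

Make the construction for $\mathcal F=\ker\partial_2$, $\mathcal K=\operatorname{im}\partial_2$ and the number $c_{i-1}(M)$. The first map of (3.4) is then injective. By (3.3), $H^0(\mathcal F\otimes\mathcal U)=0$ and $\operatorname{wd}\mathcal F\le0$. Hence $\operatorname{wd}\mathcal K\ge h_M(i-2)$, and
$$p_i(M)\ge\Delta h_M(i)-\Delta h_M(i-1)=c_i(M)-c_{i-1}(M).\qquad∎$$

## 4. Ideals with $p_i>0$

For $i\ge0$, the Koszul complex of $\mathcal H\subset V\otimes\mathcal O$ shows that $\mathcal E_i(R)=\mathcal O(i)$ and $\mathcal Z_i(R)=\operatorname{im}\partial_2$. An ideal $J\subseteq R$ therefore gives a map $\varphi:\mathcal E_i(J)\to\mathcal O(i)$.

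**Lemma 4.1.** *For $i\ge0$,*
$$p_i(R/J)=i+1-\min\{\operatorname{wd}(\mathcal E_i(J)/\mathcal N):\mathcal N\subseteq\ker\varphi\}.$$
*In particular, $p_i(R/J)\le i+1$.*

*Proof.* Put $B=R/J$. The snake lemma gives an exact sequence
$$\mathcal Z_i(R)\to\mathcal Z_i(B)\to\mathcal E_i(J)\xrightarrow{\varphi}\mathcal O(i)\to\mathcal E_i(B)\to0.$$
Let $\mathcal K_0$ be the image of the first map. Since $(\Lambda^2\mathcal H)(1)$ is globally generated, every quotient of $\mathcal K_0$ has nonnegative width. Thus $\operatorname{wd}(\mathcal K+\mathcal K_0)\ge\operatorname{wd}\mathcal K$, and in the definition of $p_i(B)$ we may assume that $\mathcal K\supseteq\mathcal K_0$.

Such $\mathcal K$ correspond to the subsheaves $\mathcal N\subseteq\ker\varphi$. By additivity,
$$h_B(i)-2h_B(i-1)+\operatorname{wd}\mathcal K=\operatorname{wd}\mathcal E_i(B)-\operatorname{wd}(\ker\varphi/\mathcal N)=i+1-\operatorname{wd}(\mathcal E_i(J)/\mathcal N).$$
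The last assertion holds because $\mathcal E_i(J)$ is globally generated. ∎

**Lemma 4.2.** *Let $i\ge0$ and $\pi\ge1$.*

(a) *Let $J$ be maximal among the ideals with $p_i(R/J)\ge\pi$. There are a generically generated reflexive sheaf $\mathcal E$, possibly zero, with $\operatorname{wd}\mathcal E\le i+1-\pi$, and a map $\psi:\mathcal E\to\mathcal O(i)$ inducing isomorphisms*
$$H^0(\mathcal E(m-i))\cong J_m\qquad\text{for all }m\le i.$$

(b) *For any ideal $J$, if $i\ge1$ and $p_{i-1}(R/J)=0$, then $p_i(R/J)=0$.*

*Proof.* (a) Choose $\mathcal N$ maximal among the subsheaves attaining the minimum in Lemma 4.1, and put $\mathcal E^\circ=\mathcal E_i(J)/\mathcal N$. Every nonzero subsheaf of $\ker(\mathcal E^\circ\to\mathcal O(i))$ then has negative width. In particular, $\mathcal E^\circ$ is torsion-free.

Let $\mathcal E$ be the double dual of $\mathcal E^\circ$. It has the same width, and the map to $\mathcal O(i)$ extends to a map $\psi$ on $\mathcal E$. A nonzero section $\sigma$ of $\ker\psi$ would give a subsheaf $\mathcal O\sigma\cap\mathcal E^\circ$ of width one in the kernel above. So $\psi$ is injective on $H^0(\mathcal E)$, and hence on $H^0(\mathcal E(m-i))$ for all $m\le i$.

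Define an ideal $J'$ by $J'_m=\psi H^0(\mathcal E(m-i))$ for $m\le i$ and $J'_m=R_m$ for $m>i$. An element $f\in J_m$ with $m\le i$ gives a map
$$\mathcal O(i-m)=\mathcal E_i(R(-m))\to\mathcal E_i(J)\to\mathcal E$$
whose composite with $\psi$ is $f$. Thus $J\subseteq J'$.

For $0\le m\le i$, let $\mathcal G_m\subseteq\mathcal E(m-i)$ be the subsheaf generated by global sections. It is a quotient of $\mathcal E_m(J')$, compatibly with the maps to $\mathcal O(m)$. Lemma 4.1 and (3.1) give
$$p_m(R/J')\ge m+1-\operatorname{wd}\mathcal G_m,\qquad\operatorname{wd}\mathcal G_m+(i-m)\operatorname{rank}\mathcal G_m\le\operatorname{wd}\mathcal E.\tag{4.1}$$
For $m=i$ we get $p_i(R/J')\ge\pi$. So $J'=J$ by maximality.

(b) Suppose that $p_i(R/J)>0$. Enlarge $J$ as in (a), with $\pi=1$; this preserves $p_{i-1}(R/J)=0$. Whether or not $\mathcal G_{i-1}$ is zero, (4.1) gives $\operatorname{wd}\mathcal G_{i-1}\le i-1$. Then $p_{i-1}(R/J)\ge1$, a contradiction. ∎

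We now bound the number of sections of a sheaf of small width.

**Lemma 4.3.** *Let $\mathcal E$ be a generically generated torsion-free sheaf on $\mathbb P^2$ over an infinite field, with $\operatorname{wd}\mathcal E\le w$. For $a\ge0$,*
$$h^0(\mathcal E(-a))\le\binom{w-a+1}2.$$
*If every rank one subsheaf of $\mathcal E$ has width at most $w/2$, then*
$$h^0(\mathcal E(-a))\le\tfrac14(w-2a+1)_+^2.$$

*Proof.* Let $\mathcal G(-a)\subseteq\mathcal E(-a)$ be the subsheaf generated by global sections, and let $r$ be its rank. Restriction of sections to a general line $L$ factors through the globally generated bundle $\mathcal G(-a)|_L$. Hence
$$h^0(\mathcal E(-a))-h^0(\mathcal E(-a-1))\le h^0(\mathcal G(-a)|_L)=\operatorname{wd}\mathcal G-ar.$$
By (3.1), the right side is at most $(w-a)_+$. Under the extra hypothesis it is at most $(w-2a)_+$, as one sees by separating the cases $r=0$, $r=1$ and $r\ge2$. Now sum these bounds over $a,a+1,\dots$. ∎

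**Lemma 4.4.** *Let $\mathcal E$ be a generically generated torsion-free sheaf on $\mathbb P^3$ with $\operatorname{wd}\mathcal E\le w$. Then*
$$h^0(\mathcal E(-2))\le\binom w3,\qquad h^0(\mathcal E(-1))-h^0(\mathcal E(-2))\le\binom w2.$$
*If every rank one subsheaf of $\mathcal E$ has width at most $w/2$, these bounds improve to $\frac14\binom{w-1}3$ and $\frac14(w-1)_+^2$, respectively.*

*Proof.* Let $\mathbb I=\{(x,H):x\in H\}$ be the point–plane incidence variety. The projection $\alpha:\mathbb I\to\mathbb P^3$ is a $\mathbb P^2$-bundle, so $\alpha^*$ preserves torsion-freeness.

Let $\mathcal E_\eta$ be the restriction of $\alpha^*\mathcal E$ to the generic plane, which is defined over the function field of the dual projective space. It is torsion-free and generically generated, it has the same width as $\mathcal E$, and
$$h^0(\mathcal E(-a))-h^0(\mathcal E(-a-1))\le h^0(\mathcal E_\eta(-a)).$$
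We have the identities
$$\sum_{a\ge2}\binom{w-a+1}2=\binom w3,\qquad\sum_{a\ge2}(w-2a+1)_+^2=\binom{w-1}3.$$
So the result follows from Lemma 4.3 once we prove the following claim: *if $\mathcal E_\eta$ has a saturated rank one subsheaf of width $s>w/2$, then so does $\mathcal E$.*

Extend the given subsheaf to a saturated subsheaf $\mathcal S\subseteq\alpha^*\mathcal E$. Let $H,H'$ be two general planes. The line $L=H\cap H'$ is general in each of them. So $\mathcal S_H|_L$ and $\mathcal S_{H'}|_L$ are line subbundles of width $s$ in the generically generated bundle $\mathcal E|_L$. They coincide, since otherwise their direct sum would be a subsheaf of width $2s>w$, contrary to (3.1).

Thus, for general $x$, the line $\mathcal S_H(x)\subseteq\mathcal E(x)$ does not depend on the general plane $H$ through $x$. These lines define a saturated rank one subsheaf $\mathcal E'\subseteq\mathcal E$. The subsheaves $\alpha^*\mathcal E'$ and $\mathcal S$ are saturated and agree generically, so they are equal. Hence $\operatorname{wd}\mathcal E'=s$. ∎

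**Proposition 4.5.** *Let $n\ge0$ and $0\le w\le n+2$, and suppose that $p_{n+2}(R/J)\ge n+3-w$. There is an ideal $J^\sharp\supseteq J$ with the following two properties.*

(a) *If $c_{n+2}(M)=0$, then every homomorphism $M\to R/J^\sharp$ is zero.*

(b) *One of the following holds.*

* **(I)** *We have $h_{J^\sharp}(n)\le\frac14\binom{w-1}3$ and $\Delta h_{J^\sharp}(n+1)\le\frac14(w-1)_+^2$.*
* **(II)** *There are integers $s>t\ge0$ with $s+t=w$, and a nonzero form $Q\in J^\sharp$ of degree $u=n+3-s$, such that*
$$h_{J^\sharp/(Q)}(n)\le\binom t3,\qquad\Delta h_{J^\sharp/(Q)}(n+1)\le\binom t2.$$

*Proof.* Choose $J^\sharp\supseteq J$ maximal subject to $p_{n+2}(R/J^\sharp)\ge n+3-w$. If $c_{n+2}(M)=0$, then $p_{n+2}(M)=0$ by Proposition 3.1(b). By Proposition 3.1(a), factoring out the image of $M$ does not decrease $p_{n+2}(R/J^\sharp)$. Maximality now gives (a).

Take $\mathcal E$ and $\psi$ from Lemma 4.2(a), with $i=n+2$, so that $\operatorname{wd}\mathcal E\le w$. If all rank one subsheaves of $\mathcal E$ have width at most $w/2$, then Lemma 4.4 gives (I).

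Otherwise $\mathcal E$ has a saturated rank one subsheaf of width $s$ with $w/2<s\le w$. This subsheaf is reflexive, so it is isomorphic to $\mathcal O(s-1)$. It has nonzero sections, so $\psi$ restricts on it to multiplication by a nonzero form $Q\in J^\sharp$ of degree $n+3-s$.

The quotient $\mathcal G=\mathcal E/\mathcal O(s-1)$ is torsion-free and generically generated, and its width is at most $t=w-s$. Line bundles on $\mathbb P^3$ have no $H^1$, so
$$(J^\sharp/(Q))_m\cong H^0(\mathcal G(m-n-2))\qquad\text{for }m\le n+2.$$
Lemma 4.4 applied to $\mathcal G$ gives (II). ∎

## 5. Expanding quotients of Gorenstein algebras, and unimodality

Let $A=R/I$ be Artinian Gorenstein of socle degree $e$. We regard the zero ring as Gorenstein of every socle degree. For a form $Q$ of degree $u$, the algebra $A'=R/(I:Q)$ is then Gorenstein of socle degree $e-u$, and $QA\cong A'(-u)$.

For a quotient $B=A/\mathfrak a$, the ideal $X=(0:_A\mathfrak a)$ is the graded dual of $B$, with $X_m=(B_{e-m})^*$. Quotients of $X$ are dual to submodules of $B$. Therefore
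$$c_m(X)=\kappa_{e+1-m}(B),\qquad\text{and in particular}\qquad c_m(A)=\kappa_{e+1-m}(A).\tag{5.1}$$

**Lemma 5.1.** *Write $e=n+k$ with $n<k$, and let $B=A/\mathfrak a$ and $X=(0:_A\mathfrak a)$.*

(a) *If $B$ is $(n,k)$-expanding, then $X\subseteq\mathfrak a$. If also $B\ne0$, then $h_B(n)<h_{\mathfrak a}(n)$.*

(b) *Let $Q$ be a form of degree $u$, and put $n'=n-u$. Suppose that the image of $X_n$ in $A/QA$ has dimension at most $\varepsilon$. Then $B$ has an ideal $N$ such that $B/N$ is an $(n',k)$-expanding quotient of $A'=R/(I:Q)$ and*
$$h_N(k)-h_N(n')\le\varepsilon.$$

*Proof.* (a) Let $X'$ be the image of $X$ in $B$, and suppose that $X'\ne0$. As a submodule of $B$, it satisfies $h_{X'}(k)>h_{X'}(n)$. As a quotient of $X$, it is dual to a nonzero submodule of $B$, so it satisfies the opposite strict inequality. Hence $X'=0$. If $B\neq 0$, then $h_B(n)<h_B(k)=h_X(n)\le h_{\mathfrak a}(n)$.

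(b) Put $B_1=A/(\mathfrak a+(0:_AQ))$, a quotient of both $B$ and $A'$. Its dual is $X\cap QA$, so $h_{B_1}(k)\ge h_B(k)-\varepsilon$. Also $h_{B_1}(n')\le h_B(n')$. Now apply Lemma 2.4(a) to $B_1$ and the pair $(n',k)$. ∎

Nonzero expanding quotients do occur. Let $A$ have Macaulay dual generator $X_0^3X_1X_2+X_0X_1^3X_3$, so that $e=5$. The four-dimensional space $Y=\langle x_0,x_1\rangle\langle x_2,x_3\rangle\subseteq A_2$ has $\dim VY=3$. So no matrix of linear forms is injective on $A_2^d$, although $h_A(2)=h_A(3)$. The next theorem restricts how such failures can happen.

**Theorem 5.2.** *Let $-2\le n<k$, and let $A$ be an Artinian Gorenstein quotient of $R$ of socle degree $n+k$. Every $(n,k)$-expanding quotient $B$ of $A$ satisfies $p_i(B)=0$ for all $i\ge n+2$.*

*Proof.* We use induction on $n$. If $n<0$, then $A_k=0$ and so $B=0$.

Let $n\ge0$ and write $B=R/J$. By Lemma 4.2(b), it suffices to show that $p_{n+2}(B)=0$. Suppose not, and apply Proposition 4.5 with $w=n+2$.

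By Lemma 5.1(a), $h_B(n)<h_J(n)$, so $h_J(n)>\frac12\binom{n+3}3$. This excludes (I). Hence (II) holds, with $t=u-1$ and $s\ge u\ge1$. Put
$$\varepsilon=\binom{u-1}3,\qquad n'=n-u=s-3\ge u-3\ge-2.$$
The image of $J_n$ in $R/(Q)$ has dimension at most $\varepsilon$. Since $X\subseteq J/I$ by Lemma 5.1(a), Lemma 5.1(b) applies. It gives an $(n',k)$-expanding quotient $B'=B/N$ of a Gorenstein algebra of socle degree $n'+k$, with
$$h_N(k)-h_N(n')\le\varepsilon.\tag{5.2}$$

By induction, $p_i(B')=0$ for $i\ge n'+2$. By Proposition 3.1, the same holds for $B'/QB'$, and so
$$c_m(B'/QB')\le c_{n'+1}(B'/QB')\le P_u(n'+1)\qquad(m\ge n'+1).$$
By Lemma 2.4(b), $c_m(N)=\Delta h_N(m)$ for $m\le n$. Applying (2.1) to $N\to B/QB\to B'/QB'\to0$ gives
$$\Delta h_{B/QB}(m)\le c_m(B/QB)\le\Delta h_N(m)+P_u(n'+1)\qquad(n'<m\le n).$$
Sum these inequalities, and use $h_{B/QB}(n)\ge h_{R/(Q)}(n)-\varepsilon$ and $h_{B/QB}(n')\le h_{R/(Q)}(n')$. We obtain
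$$h_N(n)-h_N(n')\ge\sum_{m=n'+1}^n\bigl(P_u(m)-P_u(n'+1)\bigr)-\varepsilon=u\binom u2-\varepsilon\ge\varepsilon.$$
The equality uses $n'+2\ge u-1$.

Together with (5.2), this gives $h_N(k)\le h_N(n)$. Since $B$ is $(n,k)$-expanding, $N=0$. But then $p_{n+2}(B)=p_{n+2}(B')=0$, a contradiction. ∎

**Corollary 5.3.** *Let $A$ be an Artinian Gorenstein quotient of $R$ of socle degree $e=n+k$, where $0\le n<k$. Then*
$$c_k(A)\le c_m(A)\qquad\text{for }n+1\le m\le k.$$
*In particular, $h_A$ is unimodal.*

*Proof.* Take a quotient $B$ of $A$ as in (2.2). Theorem 5.2 and Proposition 3.1(b) give
$$c_k(A)=c_k(B)\le c_m(B)\le c_m(A).$$
By (5.1), $\Delta h_A(n+1)=c_{n+1}(A)-c_k(A)\ge0$ whenever $0\le n<e/2$. ∎

## 6. Macaulay's inequalities

Keep $A=R/I$ as above, and put $g_m=\Delta h_A(m)$.

**Proposition 6.1.** *Let $2\le j+1\le e/2$, and suppose that $\pi=g_{j+1}-g_j$ is positive. Then $\pi\le j+2$ and $g_j\ge P_\pi(j)$.*

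*Proof.* Put
$$n=j-1,\qquad k=e-n\ge n+4,\qquad w=j+2-\pi,\qquad\kappa=\kappa_j(A)=c_k(A).$$
By (5.1) and Corollary 5.3, $\kappa_{j+1}(A)=c_{k-1}(A)\ge\kappa$. Hence
$$p_{n+2}(A)\ge c_{j+1}(A)-c_j(A)=\pi+\kappa_{j+1}(A)-\kappa\ge\pi=n+3-w.$$
Lemma 4.1 gives $\pi\le j+2$, so $0\le w\le n+2$. We must prove that
$$g_j\ge\binom{j+2}2-\binom w2.\tag{6.1}$$

Apply Proposition 4.5 to $I$, obtaining an ideal $J^\sharp\supseteq I$. Let $B=A/\mathfrak a$ be a quotient as in (2.2), and let $X=(0:_A\mathfrak a)$. Thus $c_k(B)=\kappa$, and $c_m(B)=\Delta h_B(m)$ for $m\le k$. By (5.1), $c_{n+2}(X)=\kappa_{k-1}(B)=0$. Proposition 4.5(a) therefore gives
$$X\subseteq J^\sharp/I.\tag{6.2}$$

**Case (I).** By (6.2), $h_B(k)=h_X(n)\le\frac14\binom{w-1}3$. Lemma 2.2 with $a=0$ gives
$$\kappa\le\frac{3h_B(k)}{k+3}\le\frac{(w-1)_+^3}{8(k+3)}\le\frac18(w-1)_+^2.$$
Also $c_j(A)\ge\Delta h_{R/J^\sharp}(j)\ge\binom{j+2}2-\frac14(w-1)_+^2$. Therefore
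$$g_j=c_j(A)-\kappa\ge\binom{j+2}2-\frac38(w-1)_+^2,$$
which implies (6.1).

**Case (II).** Here $w=s+t$ with $s>t\ge0$, and $u=n+3-s=\pi+t$. Put
$$\varepsilon=\binom t3,\qquad n'=n-u=s-3\ge-2,\qquad\delta=k-n'>u>t.$$

*Step 1: reduction to an ideal $W$ containing $QA$.* Choose a submodule $D\subseteq A/QA$, generated in degree $n$, with $-\Delta h_D(j)=\kappa_j(A/QA)$. No submodule of $D$ has a larger value of $-\Delta h(j)$, so $c_j(D)=0$. By Lemma 2.2,
$$c_m(D)=0\qquad(m\ge j).\tag{6.3}$$
Since $Q\in J^\sharp$, Proposition 4.5(a) shows that $D\subseteq J^\sharp/(I+(Q))$. Hence
$$h_D(n)\le\varepsilon.\tag{6.4}$$

Let $W\subseteq A$ be the preimage of $D$. Then
$$\Delta h_{A/W}(j)=c_j(A/QA)\ge\Delta h_{R/J^\sharp}(j)\ge\binom{j+2}2-\binom s2-\binom t2=\binom{j+2}2-\binom w2+st.$$
Also $\Delta h_W(j)=c_j(W)-\kappa_j(W)\ge c_j(W)-\kappa$. So (6.1) will follow from
$$c_j(W)\ge\kappa-st.\tag{6.5}$$

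*Step 2: a lower bound for $c_j(W)$.* By (6.2), the image of $X_n$ in $A/QA$ has dimension at most $\varepsilon$. Lemma 5.1(b) and Theorem 5.2 give a quotient $B'=B/N$ of $A'=R/(I:Q)$ such that
$$h_N(k)-h_N(n')\le\varepsilon,\qquad p_m(B')=0\quad(m\ge n'+2).\tag{6.6}$$

There is an exact sequence $0\to A'\to W(u)\to D(u)\to0$. Let $M$ be the quotient of $W(u)$ by $\ker(A'\to B')$. Then
$$0\to B'\to M\to D(u)\to0$$
is exact. By (6.3), (6.6) and Proposition 3.1, $p_m(M)=0$ for $m\ge n'+2$. Consequently
$$\Delta h_M(m)\le c_m(M)\le c_{n'+1}(M)\le c_j(W)\qquad(m\ge n'+1).$$
Sum over $n'<m\le k$, and use (6.4) and (6.6). This gives
$$\delta\,c_j(W)\ge h_M(k)-h_M(n')\ge h_B(k)-h_B(n')-2\varepsilon.\tag{6.7}$$

*Step 3: a lower bound for the growth of $B$.* Let $N_0\subseteq N$ be the ideal generated by the elements of $N$ of degree at most $n'+2$. The modules $B/N_0$ and $B'$ agree through degree $n'+2$, so $p_{n'+2}(B/N_0)=0$. By Lemma 4.2(b), $p_m(B/N_0)=0$ for all $m\ge n'+2$. For $n'<m\le k$, Proposition 3.1(b) and (2.1) now give
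$$\Delta h_B(m)=c_m(B)\ge c_m(B/N_0)\ge c_k(B/N_0)\ge\kappa-c_k(N_0).\tag{6.8}$$

Since $N_0\subseteq B$, we have $c_m(N_0)=\Delta h_{N_0}(m)\ge0$ for $m\le k$. Lemma 2.2 with $a=n'+2$ yields
$$\frac{\delta+1}3\,c_k(N_0)\le h_{N_0}(k)-h_{N_0}(n')\le h_N(k)-h_N(n')\le\varepsilon.$$
Summing (6.8) therefore gives
$$h_B(k)-h_B(n')\ge\delta\kappa-3\varepsilon.$$

Combining this with (6.7), we get $c_j(W)\ge\kappa-5\varepsilon/\delta$. Finally,
$$\frac{5\varepsilon}{\delta}\le\frac{5t^3}{6\delta}\le t^2\le st.$$
This proves (6.5). ∎

**Proof of Theorem A.** By Corollary 5.3, $g_j\ge0$ for $j\le e/2$.

Let $2\le j+1\le e/2$ and put $\pi=g_{j+1}-g_j$. If $\pi\le0$, then $g_{j+1}\le g_j\le g_j^{\langle j\rangle}$.

If $\pi>0$, Proposition 6.1 gives $\pi\le j+2$ and $g_j\ge P_\pi(j)$. Since $P_\pi$ is the Hilbert function of a plane curve of degree $\pi$, Macaulay's theorem gives
$$P_\pi(j)^{\langle j\rangle}\ge P_\pi(j+1)=P_\pi(j)+\pi.$$
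The function $a\mapsto a^{\langle j\rangle}$ is strictly increasing on the nonnegative integers. Hence
$$g_j^{\langle j\rangle}\ge P_\pi(j)^{\langle j\rangle}+g_j-P_\pi(j)\ge g_j+\pi=g_{j+1}.\qquad∎$$

## 7. Codimension three

**Proof of Theorem B.** Maximal rank is an open condition, and the number of generators of an ideal is unchanged by field extension. So we may assume that $\mathbb K$ is algebraically closed. Write $A$ as a quotient of $S=R/(x_0)$.

*Claim. If $A$ has socle degree $n+k$ with $n<k$, then its only $(n,k)$-expanding quotient is zero.*

We use induction on $n$, the case $n<0$ being clear. Let $n\ge 0$, and suppose that $B=S/J\ne0$ is such a quotient. Then $B_n\ne0$, and Lemma 2.3 gives $\Delta h_B(n+1)>0$. Equivalently, $\Delta h_J(n+1)\le n+1$.

Form the sheaves of §3 on $\mathbb P^2=\operatorname{Proj}S$. There $\operatorname{wd}\mathcal H=1$ and $\Lambda^2\mathcal H=\mathcal O(-1)$. The sheaf $\mathcal Z_{n+1}(J)$ embeds in $\mathcal Z_{n+1}(S)\cong S_{n-1}\otimes\mathcal O(-1)$, so its width is nonpositive. Hence
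$$\operatorname{wd}\mathcal E_{n+1}(J)\le\Delta h_J(n+1)\le n+1.$$
As in the proof of Lemma 4.2(a), pass to a quotient of minimal width through which the map to $\mathcal O(n+1)$ factors. We obtain a globally generated torsion-free sheaf $\mathcal E$ of width at most $n+1$ and a map $\psi:\mathcal E\to\mathcal O(n+1)$. Every nonzero subsheaf of $\ker\psi$ has negative width, and $J_n\subseteq\psi H^0(\mathcal E(-1))$.

By Lemma 5.1(a), $h_J(n)>\frac12\binom{n+2}2>n^2/4$. So by Lemma 4.3, $\mathcal E$ has a saturated rank one subsheaf $\mathcal E'$ of width $s>(n+1)/2$. On the double dual of $\mathcal E'$, the map $\psi$ is multiplication by a nonzero form $Q$ of degree $u=n+2-s$, where $1\le u\le s$. Lemma 4.3 applied to $\mathcal E/\mathcal E'$ shows that the image of $J_n$ in $S/(Q)$ has dimension at most $\varepsilon=\binom{u-1}2$.

Put $n'=n-u\ge u-2$, and apply Lemma 5.1. By induction $B/N=0$, so
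$$h_B(k)-h_B(n')\le\varepsilon.$$
On the other hand, $h_{QB}(n)\ge h_{QB}(n')$ by Lemma 2.4(b), and $\Delta h_{S/(Q)}(m)=u$ for $m\ge u-1$. Hence
$$h_B(n)-h_B(n')\ge h_{B/QB}(n)-h_{B/QB}(n')\ge u^2-\varepsilon\ge\varepsilon.$$
Thus $h_B(k)\le h_B(n)$, a contradiction. This proves the claim.

Let $e$ be the socle degree of $A$. By the claim and (2.2), $c_m(A)=0$ for $m\ge(e+1)/2$. By (5.1), $\kappa_m(A)=0$ for $m\le(e+1)/2$. A matrix $\mathbf L$ computing all the numbers $c_m(A)$ therefore has maximal rank in every degree.

Finally, $\sum_m c_m(M)=\sum_m\kappa_m(M)$ for every module $M$ of finite length. So the minimal number of generators of a homogeneous ideal $\mathfrak a\subseteq A$ is
$$\sum_m\dim(\mathfrak a_m/V\mathfrak a_{m-1})\le\sum_mc_m(\mathfrak a)=\sum_m\kappa_m(\mathfrak a)\le\sum_m\kappa_m(A)=\sum_mc_m(A)=\max_mh_A(m).\qquad∎$$
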